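# On the density of solutions, and of their singularities, for generic nonlinear differential systems

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider generic polynomial differential systems of any dimension in the complex domain. We ask where a solution goes, and where its singularities lie, when it is continued along all possible paths.

O. Costin and R. D. Costin [2] studied solutions which tend to an equilibrium in a sector at an irregular singular point of rank one. They located nearly periodic arrays of singularities at the edges of the sector. For a class of meromorphic systems they showed that these are square root branch points. Such arrays lead to further sheets, and for an Abel equation [2] relates these sheets to numerically observed chaos. The two-scale expansions of [2] cover a limited part of the Riemann surface of a solution. Here we treat the whole surface.

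We prove that, in every dimension, a generic polynomial vector field of given degree **in each variable** has all its nonconstant orbits dense and is ergodic. For the corresponding rational systems, which are of the type studied in [2], every solution has branch points densely in the complex plane. The exceptional coefficients lie in a proper real algebraic subset.

The way degrees are counted matters. In the plane, density is a classical property of generic fields of given **total** degree. We show that this statement is false in every dimension $n\ge3$ and every degree $d\ge2$: an open set of fields has an open set of closed orbits. The same argument shows that, in every degree, the Jouanolou foliation of the projective plane and its perturbations have no dense leaf.

The density proof follows a solution through systems of decreasing dimension at infinity, until a scalar equation is reached. Loops in that scalar equation then produce arbitrary small displacements of all the other variables. The counterexample comes from a norm whose critical points along the orbits are all minima.

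As an example, we show that every solution of the Abel equation of [2] is dense.

## 2. Setting

Fix $n\ge2$ and integers $d_1,\dots,d_n\ge2$. Let $\mathcal V$ be the space of vector fields

$$v=\sum_{i=1}^n f_i(y)\,\frac{\partial}{\partial y_i},\qquad \deg_{y_j}f_i\le d_j\quad\text{for all } i,j. \tag{1}$$

A *leaf* is the image of a nonconstant solution of $\dot y=f(y)$, continued along all paths in complex time. The field is *ergodic* if every measurable union of leaves is null or has null complement. With $x=y_n$ as independent variable, (1) becomes the system

$$\frac{dy_i}{dx}=\frac{f_i}{f_n},\qquad i=1,\dots,n-1. \tag{2}$$

For generic $v$, this system has an irregular singular point of rank one at $x=\infty$.

### 2.1 Planar versus higher dimensional theory

For generic planar fields of given total degree, density of the leaves is due to Khudai-Verenov [8]. Ilyashenko [5] developed the theory, including ergodicity, and Shcherbakov [12] reduced the exceptional set; see [6] for an account. These results use the holonomy of the invariant line at infinity. Nakai [11] showed that the closure of a nonsolvable group of conformal germs contains flows.

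For $n\ge3$, a generic field of given total degree has no invariant algebraic curve at infinity. Loray and Rebelo [10] constructed nonempty open sets of minimal and ergodic foliations of $\mathbb P^n$. These open sets are not claimed to be dense. To our knowledge, it has remained open whether density is a generic property of polynomial fields in dimension $n\ge3$.

In the other direction, Alvarez and Deroin [1] proved that the Jouanolou foliation [7] of degree two is structurally stable and has no dense leaf. Their numerical experiments, using other norms, suggested the same picture in a few higher degrees.

In the theory of integrability, dense branching is the obstruction sought by Kruskal's poly-Painlevé test [9]. It was established for a class of first order equations in [3].

### 2.2 Further notations: the faces at infinity

Let $X=(\mathbb P^1)^n$ and $\partial X=X\setminus\mathbb C^n$. For $I\subset\{1,\dots,n\}$, the *face* $X_I\simeq\mathbb C^I$ consists of the points whose finite coordinates are exactly $y_I=(y_i)_{i\in I}$. Faces of dimension one are *edges*, and $X_\emptyset$ is the *vertex*.

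Near $X_I$ we use the coordinates $y_I$ and $u_j=1/y_j$, $j\notin I$. We put

$$F_i=f_i\prod_{j\notin I}u_j^{d_j},\qquad i=1,\dots,n.$$

These are polynomials in $(y_I,u)$, and $v$ is proportional to

$$\sum_{i\in I}F_i\,\frac{\partial}{\partial y_i}-\sum_{j\notin I}u_j^2F_j\,\frac{\partial}{\partial u_j}. \tag{3}$$

Thus every face is invariant and carries the field $v_I=\sum_{i\in I}F_i(y_I,0)\,\partial/\partial y_i$. This field is again of the form (1), in fewer variables.

The *singular points* are the zeros of the fields $v_I$, including those of $v$, and the vertex. All other points of $X$ are *regular*.

The closure in $X$ of a leaf is invariant under the local flows of (3). Hence, if it contains a regular point of a face, it contains the leaf of $v_I$ through that point.

### 2.3 Genericity assumptions

Let $P=(p,0)\in X_I$ be a singular point. Write $\mathbf F=(F_i)_{i\in I}$ and $c_j=F_j(P)$ for $j\notin I$.

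**(a)** The matrix $A=\partial\mathbf F/\partial y_I(P)$ is invertible, and all $c_j$ are nonzero.

By Bézout's theorem, there are then at most $M$ singular points, where $M$ depends only on $n$ and the degrees.

**(b)** If at least two indices lie outside $I$, then for some distinct $j,k\notin I$ the following number $\mu$ is nonzero. Put

$$b=-A^{-1}\sum_{l\notin I}\frac{c_k}{c_l}\,\frac{\partial\mathbf F}{\partial u_l}(P).$$

Then $\mu$ is the derivative of $F_j/F_k$ at $P$ along the vector $\big(b,(c_k/c_l)_{l\notin I}\big)$. For $I=\emptyset$, the terms involving $A$ and $b$ are absent.

**(c)** If $k$ is the only index outside $I$, put $x=y_k$. The system $dy_I/dx=\mathbf F/F_k$ has a unique formal solution $\hat y=p+O(1/x)$ in powers of $1/x$. For every $i\in I$, no nonzero polynomial $Q$ of degree at most $2M$ satisfies $Q(x,\hat y_i)=0$.

We impose (a)–(c) at all singular points of $v$. We also impose them on each field $v_I$ with $|I|\ge2$, regarded as a field in its own variables.

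The last assumption concerns the edges. Near $X_{\{i\}}$ write $z=y_i$ and $m=n-1$. Relabel the other coordinates as $y=(y_1,\dots,y_m)$. The leaves satisfy

$$\frac{dy}{dz}=r(z,u),\qquad r=(F_j/F_i)_{j\ne i}. \tag{4}$$

Let $\gamma_1,\gamma_2$ be loops based at a regular point $z_0$, each surrounding one zero of $F_i(z,0)$, the two zeros being distinct. Define vectors in $\mathbb C^m$ by

$$\omega_a=\oint_{\gamma_a}r(z,0)\,dz,\qquad \beta_a^k=\oint_{\gamma_a}\frac{\partial r}{\partial u_k}(z,0)\,dz,\qquad B_k=\omega_{1,k}\,\beta_2^k-\omega_{2,k}\,\beta_1^k .$$

Here $\omega_{a,k}$ is the $k$-th component of $\omega_a$.

**(d)** On each edge, the loops can be chosen so that:

- all $\omega_{2,k}$ are nonzero;
- the $2m$ numbers $\tau_k=\omega_{1,k}/\omega_{2,k}$ and $\overline{\tau_k}$ are distinct;
- $B_1,\dots,B_m$ are linearly independent.

In §6 we check that (a)–(d) hold outside a proper real algebraic subset of $\mathcal V$.

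### 2.4 Heuristic discussion

Near a singular point of the face $x=\infty$, system (2) has the form considered in [2]. The leading term of the two-scale expansion of [2] parametrizes a leaf of that face. So the solution accumulates on this leaf, and the arrays of singularities reflect the geometry of the leaf.

The face carries a field of the same kind as $v$. The process can therefore be repeated, until the solution comes close to an edge.

Near an edge, the loops $\gamma_a$ act almost as translations of the large variables. Their commutators are small, and become smaller farther out. We may carry a point far out, apply a commutator many times, and carry the result back. In the limit this gives a continuous family of displacements. Assumption (d) ensures that all directions occur.

## 3. Main results

### 3.1 Density of solutions and of singularities

**Theorem 1.** *Let $n\ge2$ and $d_1,\dots,d_n\ge2$. If $v\in\mathcal V$ satisfies (a)–(d), then every leaf of $v$ is dense in $\mathbb C^n$ and $v$ is ergodic. In particular, this holds for all $v$ outside a proper real algebraic subset of $\mathcal V$.*

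**Theorem 2.** *For $v$ outside a proper real algebraic subset of $\mathcal V$, every solution of (2), continued along all paths, has the following properties.*

*(i) For every $x_0\in\mathbb C$, the values of its branches at $x_0$ are dense in $\mathbb C^{n-1}$.*

*(ii) The points at which some branch has a square root branch point are dense in the $x$-plane.*

*Moreover, every measurable constant of motion of (2) is constant almost everywhere.*

**Comments.**

1. No solution is excepted, and the nonlinearity need not be small. In particular, the theorems apply to the solutions given by transseries at $x=\infty$.

2. The constants beyond all orders are first integrals in a sector. By Theorem 2, they cannot extend to single-valued first integrals of the system.

3. We make no claim when some $d_j$ equals $1$. An edge then has only one finite singular point.

### 3.2 Systems of given total degree

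For $d\ge2$, consider the Jouanolou field

$$J=z_2^d\,\frac{\partial}{\partial z_1}+z_3^d\,\frac{\partial}{\partial z_2}+z_1^d\,\frac{\partial}{\partial z_3}.$$

We also regard it as a field on $\mathbb C^n=\mathbb C^3\times\mathbb C^{n-3}$, whose last $n-3$ components are zero.

**Theorem 3.** *Let $d\ge2$.*

*(i) Let $n\ge3$, and let $v$ be a polynomial field on $\mathbb C^n$ of total degree at most $d$. If the coefficients of $v$ are close enough to those of $J$, then a nonempty open subset of $\mathbb C^n$ is filled by leaves which are closed in $\mathbb C^n$. No leaf of $v$ is dense, and $v$ is not ergodic.*

*(ii) No foliation of $\mathbb P^2$ of degree $d$ which is close enough to the one induced by $J$ has a dense leaf.*

**Comments.**

1. For fields of given total degree $d\ge2$, generic density therefore holds in dimension two and in no higher dimension.

2. For $d=2$, part (ii) is due to Alvarez and Deroin [1]. The use of a norm whose critical points on leaves are minima, and of its gradient flow, is their idea. The new ingredient is Lemma 7, which supplies such a norm in every degree. We do not prove structural stability.

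## 4. Proofs and further results

### 4.1 Descent to an edge

Let $\widetilde\Delta_R$ denote the universal covering of $\{|x|>R\}$.

**Lemma 4.** *Let $G(u,y)$ be holomorphic near $(0,p)$, with $G(0,p)=0$ and $\partial_yG(0,p)$ invertible. The system $y'=G(1/x,y)$ has at most one solution on $\widetilde\Delta_R$ which tends to $p$ as $|x|\to\infty$, uniformly in $\arg x$. Such a solution is single-valued and holomorphic at infinity.*

*Proof.* The difference $\delta$ of two such solutions satisfies $\delta'=(\partial_yG(0,p)+o(1))\,\delta$. Hence $|\delta|\le C|\delta'|$ for large $|x|$.

Cauchy's estimate on discs of radius $2C$ gives, for large $s$,

$$\sup_{|x|\ge s}|\delta|\le\tfrac12\sup_{|x|\ge s-2C}|\delta|.$$

So $\delta=O(e^{-c|x|})$ uniformly, for some $c>0$. By the Phragmén–Lindelöf principle in a half-plane, $\delta=0$.

Applying this to $y(x)$ and $y(xe^{2\pi i})$ shows that $y$ is single-valued. It is bounded, hence holomorphic at infinity. ∎

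**Proposition 5.** *Under (a)–(c), the closure in $X$ of every leaf contains a regular point of an edge.*

*Proof.* It suffices to show that the closure $K$ of a leaf contains a regular point of $\partial X$. Indeed, $K$ then contains a leaf of a face of lower dimension, and we repeat the argument in that face until an edge is reached.

A leaf cannot be bounded, since the corresponding solution would be entire and bounded. Thus $K$ meets $\partial X$. Suppose that it does so only at singular points.

*Step 1: continuation near a point of $K\cap\partial X$.* Let $P=(p,0)\in K\cap X_I$ be such a point. Choose $k\notin I$, taking it as in (b) if at least two indices lie outside $I$. Put $x=y_k$.

Let $\mathcal N$ be a small closed polydisc around $P$ in the coordinates $(y_I,u)$. We take it so that $F_k\ne0$ on $\mathcal N$ and $P$ is its only singular point. Then $K\cap\mathcal N\cap\partial X=\{P\}$. By compactness:

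- the points of $K\cap\mathcal N$ tend to $P$ uniformly as $|x|\to\infty$;
- the part of $K\cap\mathcal N$ over a bounded set of $x$ is bounded in $\mathbb C^n$.

For large $R$, the set $K\cap\mathcal N\cap\{|x|\ge R\}$ therefore avoids the boundary of $\mathcal N$. The solution of $dy_l/dx=F_l/F_k$ through any finite point of this set continues along every path in $|x|\ge R$, and stays in the set.

We obtain solutions on $\widetilde\Delta_R$ which tend uniformly to $P$. Each of them is bounded over every circle $|x|=\mathrm{const}$, uniformly on all sheets.

*Step 2: only one coordinate of $P$ is infinite.* Suppose otherwise. For $l\notin I$ we have $dy_l/dx=c_l/c_k+o(1)$. Integration along radii gives, uniformly in $\arg x$,

$$u_l=\frac{c_k}{c_l}\,\frac1x+o(1/x).$$

Cauchy's estimate on discs of radius $|x|/2$ gives $dy_I/dx=o(1/x)$. Hence $\mathbf F=o(1/x)$ along the solution. Since $A$ is invertible, it follows that $y_I=p+b/x+o(1/x)$.

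For the index $j$ in (b), we conclude that

$$\frac{dy_j}{dx}=\frac{c_j}{c_k}+\frac{\mu}{x}+o(1/x).$$

On a sufficiently large circle, every turn therefore changes $y_j$ by a number within $|\mu|$ of $2\pi i\mu$. So $y_j$ is unbounded over that circle, contrary to Step 1.

*Step 3: an algebraic relation.* By Step 2 and Lemma 4, near each point of $K\cap\partial X$ the set $K$ is a single analytic branch. Its Taylor series is the formal solution in (c). On this branch, every coordinate has at most a simple pole.

Fix one such branch, with its indices $k\notin I$ and $i\in I$. We seek a polynomial $Q(y_k,y_i)$ of degree at most $2M$ which tends to zero along all these branches and vanishes at the zeros of $v$. This imposes at most $M(2M+1)$ linear conditions on $(M+1)(2M+1)$ coefficients. Hence a nonzero $Q$ exists.

Extend $Q$ by zero to $K\cap\partial X$. It is then continuous on the compact set $K$.

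Suppose that $\max_K|Q|>0$. The maximum is attained at a regular point of $\mathbb C^n$. By the maximum principle, $Q$ is a nonzero constant on the leaf through that point. Since $Q$ tends to zero at infinity along $K$, this leaf is bounded, which is impossible.

Thus $Q=0$ on $K$. This contradicts (c). ∎

### 4.2 Holonomy near an edge

We use the notation of (4), and put $|u|=\max_k|1/y_k|$. For small $|u|$, continuation along $\gamma_a$ defines a map $g_a$ of the transversal $\{z=z_0\}$. It sends each point to a point of the same leaf.

In the variables $u$, system (4) is holomorphic at $u=0$ along $\gamma_a$, and $du/dz=O(|u|^2)$. Integrating (4), we see that $g_a(y)-y$ is holomorphic at $u=0$, and that

$$g_a(y)=y+\omega_a+\sum_{k=1}^m\frac{\beta_a^k}{y_k}+O(|u|^2). \tag{5}$$

**Proposition 6.** *Let $g_1,g_2$ be maps of this form satisfying (d). There is $R$ such that, for every $y^0$ with $\min_k|y^0_k|\ge R$, the unit ball $U$ around $y^0$ has a holomorphic chart $\Phi$ with the following property. Every translation, read in this chart, is a locally uniform limit of compositions of $g_1^{\pm1}$ and $g_2^{\pm1}$.*

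*Consequently, every orbit which meets $U$ is dense in $U$. Every measurable invariant set is null or of full measure in $U$.*

The renormalization in the proof is the one used by Nakai [11] in one variable. Related constructions of flows in several variables appear in [10].

*Proof.* *Step 1: commutators.* The maps $y\mapsto y+\varphi(u)$, with $\varphi$ holomorphic at $0$, form a group of germs. For $g=\mathrm{id}+\varphi$ and $h=\mathrm{id}+\psi$, we have

$$g\circ h-h\circ g=[\varphi(y+\psi)-\varphi(y)]-[\psi(y+\varphi)-\psi(y)],$$

where $\varphi$ and $\psi$ are regarded as functions of $y$. The commutator $[g,h]=g\circ h\circ(h\circ g)^{-1}$ differs from the identity by a term with the same lowest order part.

Since $\partial/\partial y_k=-u_k^2\,\partial/\partial u_k$, formula (5) gives

$$[g_1,g_2]=\mathrm{id}+\sum_kB_k\,y_k^{-2}+O(|u|^3).$$

Similarly, if $h=\mathrm{id}+\sum_kC_ky_k^{-q}+O(|u|^{q+1})$ with $q\ge2$, then

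$$[g_a,h]=\mathrm{id}+q\sum_k\omega_{a,k}C_k\,y_k^{-q-1}+O(|u|^{q+2}).$$

For $s=0,\dots,2m-1$, start from $[g_1,g_2]$ and take $s$ commutators with $g_1$ and $2m-1-s$ with $g_2$. This gives maps

$$h_s=\mathrm{id}+H_s(y)+O(|u|^{2m+2}),\qquad H_s(y)=(2m)!\sum_k\tau_k^s\,\omega_{2,k}^{2m-1}\,y_k^{-2m-1}B_k .$$

At any point $\Omega$ with nonzero coordinates, the $2m$ vectors $H_s(\Omega)$ form a **real** basis of $\mathbb C^m$. Indeed, the $B_k$ are independent. A real linear relation among the $H_s(\Omega)$ would therefore give a real polynomial of degree less than $2m$ vanishing at all $\tau_k$ and $\overline{\tau_k}$.

*Step 2: a route to infinity.* Fix $m+1$ nonzero integer vectors $(a,b)$ with distinct directions, and consider the vectors $\Omega=a\omega_1+b\omega_2$.

Since $\tau_k$ is not real, for each $k$ the $m+1$ numbers $\Omega_k$ are nonzero and have distinct arguments. Let $2\theta$ be the smallest angle between two of them, over all $k$. For each $k$, at most one of them makes an angle less than $\theta$ with $-y_k^0$.

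Hence one choice of $(a,b)$ satisfies

$$|y_k^0+N\Omega_k|\ge c\,(R+N)\qquad\text{for all } k \text{ and all } N\ge0,$$

with $c>0$ independent of $y^0$ and $R$. For this choice put $g=g_1^a\circ g_2^b$. Then

$$g=\mathrm{id}+\Omega+O(|u|),\qquad Dg=\mathrm{Id}+O(|u|^2).$$

If $R$ is large, induction on $N$ gives $|g^N(y)-y-N\Omega|\le CN/R$ on $U$. In particular, all coordinates of $g^N(y)$ have modulus at least $c(R+N)/2$. Summing the errors again gives, uniformly on $U$,

$$g^N(y)=N\Omega+O(\log N),\qquad \sum_{N\ge0}\|Dg(g^N(y))-\mathrm{Id}\|\le C/R .$$

The constant in the first estimate may depend on $y^0$.

Therefore the maps $\Phi_N=g^N-g^N(y^0)$ converge uniformly on $U$ to a holomorphic map $\Phi$. For large $R$, their derivatives are within $1/2$ of the identity. So $\Phi_N$ and $\Phi$ are injective on $U$.

*Step 3: translations.* In the coordinate $w=y-g^N(y^0)$, the map $h_s$ is

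$$w\longmapsto w+N^{-2m-1}\big(H_s(\Omega)+o(1)\big),$$

uniformly for bounded $w$ as $N\to\infty$. For real $t$, its iterate of order $\lfloor tN^{2m+1}\rfloor$ thus converges to the translation by $tH_s(\Omega)$.

By Step 1, for each $e\in\mathbb C^m$ there are compositions $\kappa_N$ of the $h_s^{\pm1}$ which, in this coordinate, converge to $w\mapsto w+e$. The maps $\Phi_N^{-1}\circ\kappa_N\circ\Phi_N$ are compositions of $g_1^{\pm1}$ and $g_2^{\pm1}$. They converge locally uniformly to $\Phi^{-1}(\Phi+e)$, wherever this map is defined. This proves the first assertion, and with it the density of orbits.

The derivatives also converge, since the maps are holomorphic. The indicator function of a measurable invariant set is therefore invariant, almost everywhere, under all translations in the chart $\Phi$. So it is constant almost everywhere on $U$. ∎

### 4.3 Proof of Theorem 1

Let $\mathcal L$ be a leaf. By Proposition 5, its closure contains a regular point of an edge. The regular points of an edge form a single leaf of that edge, so the closure contains the base point $(z_0,0)$.

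Hence $\mathcal L$ meets the transversal $\{z=z_0\}$ at points with $|u|$ arbitrarily small. By Proposition 6, it is dense in a ball $U$ of this transversal. Flowing along $v$, we conclude that **the closure of every leaf has nonempty interior in $\mathbb C^n$.**

Let $K$ now be the closure of $\mathcal L$ in $\mathbb C^n$. Its boundary is closed, invariant and nowhere dense. By what we just proved, this boundary contains no leaf. It therefore consists of zeros of $v$, which are finite in number.

The complement of a finite set in $\mathbb C^n$ is connected. Hence $K=\mathbb C^n$.

For ergodicity, let $E$ be a measurable union of leaves. Its trace on $U$ is null or of full measure, by Proposition 6. Every leaf meets $U$, so countably many flow boxes starting from open subsets of $U$ cover all regular points of $\mathbb C^n$. Thus $E$ is null or has null complement.

The last assertion of the theorem is proved in §6. ∎

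### 4.4 Proof of Theorem 2

Assume (a)–(d). Assume also that $f_n$ is irreducible and depends on some variable other than $x$; this excludes only a proper algebraic subset of $\mathcal V$. The graph of a solution of (2) is a leaf, with the discrete set where $f_n=0$ removed.

By Theorem 1, no algebraic hypersurface is invariant. In particular, $f_n$ does not vanish identically on the hyperplane $\{x=x_0\}$. That hyperplane is therefore transverse to $v$ on a dense open subset. A dense leaf meets it in a dense set, which proves (i).

For the same reason, the derivative $v(f_n)$ is nonzero on a dense open subset of the hypersurface $\{f_n=0\}$. There $v$ is transverse to the hypersurface, so every leaf meets it in a dense set.

At such an intersection point we have $\dot x=0$ and $\ddot x\ne0$, while some other $\dot y_i$ is nonzero. The solution of (2) thus has a square root branch point there. The hypersurface projects onto a dense subset of the $x$-plane, which proves (ii).

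The statement about constants of motion follows from ergodicity. ∎

### 4.5 A norm whose critical points are minima

**Lemma 7.** *For every $d\ge2$ there is a positive $C^2$ function $N$ on $\mathbb C^3\setminus\{0\}$ with the following properties:*

- *$N(\lambda z)=|\lambda|^{d+1}N(z)$ for $\lambda\in\mathbb C^*$;*
- *every critical point of $N$ on a leaf of $J$ is a nondegenerate minimum;*
- *$(0,1,0)$ is such a critical point.*

*Proof.* We start with

$$N_0=\sum_{j=1}^3|z_j|^{d+1},$$

where indices are taken modulo $3$. Fix $e\in\mathbb C$ with $|e|=1$. Primes denote real derivatives along $z'=eJ(z)$.

*Critical points with $z_1z_2z_3\ne0$.* Put

$$m_j=\frac{z_j'}{z_j}=\frac{e\,z_{j+1}^d}{z_j},\qquad t_j=|z_j|^{-d-1},\qquad \frac{m_j}{t_j}=a_j+ib_j ,$$

with $a_j,b_j$ real. We have $N_0'=(d+1)\sum_ja_j$. At a critical point this vanishes for every $e$, so

$$\sum_j(a_j+ib_j)=0. \tag{6}$$

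Using $m_j'=m_j(d\,m_{j+1}-m_j)$, we find

$$\frac{N_0''}{d+1}=\sum_j\Big[d\,t_ja_j^2+t_jb_j^2+d\,t_{j+1}(a_ja_{j+1}-b_jb_{j+1})\Big].$$

Shift the index in the term $t_{j+1}a_ja_{j+1}$, and use $a_{j-1}+a_j=-a_{j+1}$. This gives

$$\frac{N_0''}{d+1}=\sum_jt_jb_j^2-d\sum_jt_j\,a_ja_{j+1}-d\sum_jt_{j+1}\,b_jb_{j+1}. \tag{7}$$

Now $|a_j+ib_j|=|z_1z_2z_3|^d\,|z_{j+2}|^{-d}$. By (6), the three numbers $|z_j|^{-d}$ satisfy the triangle inequalities.

The numbers $\sqrt{t_j}$ are their powers with exponent $(d+1)/(2d)$, which is less than $1$. So the $\sqrt{t_j}$ satisfy the **strict** triangle inequalities. They are the sides of a nondegenerate plane triangle.

If $P_1,P_2,P_3$ are the vertices of such a triangle and $\sum_j\xi_j=0$ with $\xi_j$ real, then

$$\Big|\sum_j\xi_jP_j\Big|^2=-\sum_j|P_j-P_{j+1}|^2\,\xi_j\xi_{j+1}.$$

The left side is positive unless $\xi=0$. We apply this to $\xi=a$ and to $\xi=b$, labelling the sides as in the two sums of (7). Since $a+ib\ne0$, we obtain $N_0''>0$ for every $e$.

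*Critical points with a vanishing coordinate.* The critical equation is

$$\sum_j|z_j|^{d-1}\,\overline{z_j}\,z_{j+1}^d=0.$$

If one coordinate vanishes, so does another. These points therefore lie on the axes.

By symmetry, consider a neighbourhood of the $z_2$-axis, normalized by $|z_2|=1$. We have

$$\frac{N_0''}{d+1}\ge\sum_j\big(|z_j|^{d-1}|z_j'|^2-|z_j|^d|z_j''|\big),$$

where $|z_j'|=|z_{j+1}|^d$ and $|z_j''|=d\,|z_{j+1}|^{d-1}|z_{j+2}|^d$. The right side is at least

$$|z_1|^{d-1}\Big(1-d\,|z_1||z_3|^d-d\,|z_1||z_3|^{d-1}-d\,|z_3|^d\Big).$$

Hence $N_0''\ge0$ in a cone around the axis. The function $\psi=|z_1|^2|z_2|^{d-1}$ has $\psi''=2$ on the normalized axis, so $\psi''>0$ in a smaller cone.

Choose a smooth cutoff $\chi$, invariant under scaling, supported where $z_2\ne0$ and equal to $1$ on this smaller cone. Add $\varepsilon\chi\psi$ to $N_0$, and do the same for the other two axes. Call the result $N$.

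In the three open cones, $N''>0$. Their complement is compact modulo scaling. There the property that all critical points are nondegenerate minima survives a small $C^2$ perturbation. So $N$ has the required properties for small $\varepsilon>0$. ∎

### 4.6 Proof of Theorem 3

Write points of $\mathbb C^n$ as $(z,w)$, with $z\in\mathbb C^3$. Put $\rho=N(z)^{1/(d+1)}$, which is comparable to $|z|$. Suppose that the coefficients of $v$ are within $\delta$ of those of $J$. On the region

$$\mathcal K=\{\rho\ge1,\ |w|\le\rho\}$$

we have $v-J=O(\delta\rho^d)$ and $Dv-DJ=O(\delta\rho^{d-1})$. For small $\delta$, the field $v$ has no zero there.

On a leaf, we compute the gradient and Hessian of $N$ with respect to the complex time $t$. Put $G=|\nabla N|/\rho^{2d}$; this function is bounded on $\mathcal K$. By Lemma 7, homogeneity and compactness, there are $c,\varepsilon>0$ such that, for all small $\delta$,

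$$G\le\varepsilon\quad\Longrightarrow\quad\operatorname{Hess}N\ge c\,\rho^{3d-1}\qquad\text{on }\mathcal K. \tag{8}$$

We may assume that $4\varepsilon^2\le c$.

*Gradient lines.* Parametrize an ascending gradient line by $\sigma\ge0$, with $|dt|=\rho^{1-d}d\sigma$. As long as the line stays in $\mathcal K$,

$$\frac{d\log\rho}{d\sigma}=\frac{G}{d+1},\qquad \Big|\frac{dw}{d\sigma}\Big|\le C\delta\rho .$$

By (8), whenever $0<G\le\varepsilon$ we also have

$$\frac{dG}{d\sigma}\ge c-\frac{2d}{d+1}\,G^2\ge\frac c2 .$$

So $G$ never vanishes along the line, and $G\ge\varepsilon$ for $\sigma\ge2\varepsilon/c$. From then on $\rho$ grows at least exponentially. It follows that $\int_0^\sigma\rho\le C\rho(\sigma)$, and hence

$$|w(\sigma)-w(0)|\le C\delta\,\rho(\sigma).$$

For small $\delta$, a gradient line starting at a noncritical point with $\rho>1$ and $|w|\le\rho/2$ therefore stays in $\mathcal K$. It exists for all $\sigma\ge0$, and $\rho\to\infty$ uniformly along such lines.

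*Closed leaves.* Choose $\lambda>0$ so that $\rho=2$ at $z=(0,\lambda,0)$. By Lemma 7 and the implicit function theorem, for small $\delta$ every leaf passing near $((0,\lambda,0),0)$ has a nondegenerate minimum $Z$ of $N$ near that point. The point $Z$ depends continuously on the local leaf.

Take a small disc around $Z$ in its leaf, bounded by a level curve of $N$. Let $D$ be the union of this disc and all ascending gradient lines from its boundary.

The set $D$ is open in the leaf. For each $C$, the set $D\cap\{N\le C\}$ is compact in the leaf topology, since it is reached within bounded $\sigma$. Hence $D$ is closed both in the leaf and in $\mathbb C^n$. So $D$ is the whole leaf, and $Z$ is its only critical point.

Thus an open set is filled by closed leaves, and no leaf is dense. The minima $Z$ form a local transversal which each of these leaves meets exactly once. Two disjoint open pieces of this transversal generate disjoint open invariant sets. Hence $v$ is not ergodic, and (i) is proved.

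For (ii), a nearby foliation of $\mathbb P^2$ is induced by a homogeneous field $v$ close to $J$. Scalings permute the leaves of $v$ and their critical points. The projective point $[Z]$ therefore depends only on the leaf in $\mathbb P^2$.

This gives a continuous first integral near $[0:1:0]$. It is nonconstant, since $[Z]$ lies on the leaf in question. A dense leaf would force it to be constant. ∎

## 5. Example: the Abel equation

The first example of [2] is

$$u'=u^3-z. \tag{9}$$

It is not a generic member of $\mathcal V$, but the results of §4 apply to it.

**Proposition 8.** *Every solution of (9), continued along all paths, has a dense graph in $\mathbb C^2$. Its singular points are dense in the $z$-plane.*

*Proof.* Put $u=z^{1/3}h$ and $x=\frac35z^{5/3}$. Then

$$\frac{dh}{dx}=h^3-1-\frac h{5x},\qquad \frac{dx}{dh}=\frac1{h^3-1}+\frac{h}{5(h^3-1)^2}\,\frac1x+O(x^{-2}).$$

The line $x=\infty$ plays the role of an edge. Its singular points are the cube roots of unity. The point $h=\infty$ is regular, as one sees in the coordinate $1/h$.

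Loops around $1$ and $\zeta=e^{2\pi i/3}$ give maps of the form (5), with $m=1$ and

$$(\omega_1,\omega_2)=\frac{2\pi i}{3}\,(1,\zeta),\qquad(\beta_1^1,\beta_2^1)=-\frac{2\pi i}{45}\,(1,\zeta^2).$$

Thus $\tau_1=\zeta^{-1}$ is not real, and $B_1$ is a nonzero multiple of $\zeta^2-\zeta$. So (d) holds.

The paths used in Proposition 6 lie in a simply connected neighbourhood of a ray, on which a branch of $z^{1/3}$ can be fixed. Hence every leaf which accumulates on a regular point of $x=\infty$ is dense in some open subset of $\mathbb C^2$.

Suppose that a leaf accumulates on no such point. On all its branches, $h$ then tends uniformly to a cube root of unity as $z\to\infty$. Choose the branch of $z^{1/3}$ so that this root is $1$. By Lemma 4, the solution has over large $z$ exactly the three branches

$$u=z^{1/3}\Big(1+\frac1{15x}+O(x^{-2})\Big).$$

By Painlevé's theorem on first order equations [4], a solution of (9) can be continued along every finite path, with at most algebraic singularities. Our solution therefore has three sheets everywhere, and is algebraic.

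Consider the meromorphic form $u^2dz$ on its compact Riemann surface. At the point over infinity, $u^2=z^{2/3}+\frac29z^{-1}+\cdots$, so the residue is $-2/3$. At a finite pole of $u$, put $q=1/u$. Then

$$u^2dz=-\frac{dq}{q\,(1-zq^3)},$$

and the residue is $-1$. The residues cannot sum to zero, which is a contradiction.

Thus every leaf is somewhere dense. The boundary argument of §4.3 shows that every leaf is dense.

Finally, the line $q=0$ is transverse to the leaves. Every leaf therefore meets it in a dense set, and these intersections are singular points of the solution. ∎

## 6. Appendix: genericity of the assumptions

The map $v\mapsto v_I$ is linear and surjective. It therefore suffices to treat (a)–(c) for $v$ itself.

For a fixed $I$, the pairs $(v,p)$ with $v_I(p)=0$ form a vector bundle over $\mathbb C^I$. This is an irreducible variety of the same dimension as $\mathcal V$. If a condition holds on a nonempty Zariski open subset of it, then it holds at all zeros of $v_I$ for $v$ outside a proper algebraic subset of $\mathcal V$.

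Each of (a)–(c) defines such a subset.

- Condition (a) is open. It holds for $F_i=y_i-p_i$, $i\in I$, and $F_j=1$, $j\notin I$.

- Where (a) holds, the number $\mu$ in (b) is a regular function. Adding $\eta u_k$ to $F_j$ changes it by $\eta/c_k$, so it is not identically zero.

- Where (a) holds, the coefficients of $\hat y$ are regular functions. Condition (c) asserts the linear independence of finitely many series $x^a\hat y_i^{\,b}$, and is therefore Zariski open. Take $F_k=1$, $F_i=-y_i+u_k$, and $F_l=-y_l$ for the other indices. Then $\hat y_i=\sum_{s\ge0}s!\,x^{-s-1}$ is Euler's divergent series, which is not algebraic. So (c) holds in this example.

For (d), a small perturbation ensures that $F_i(z,0)$ has $d_i\ge2$ simple zeros. Choose two of them, $z_1$ and $z_2$.

The vectors $\omega_a$ are fixed nonzero multiples of $(F_j(z_a,0))_{j\ne i}$. They can be varied independently, by adding polynomials of degree one in $z$ to the $F_j$. Adding $u_k$ times such polynomials then varies the vectors $\beta_a^k$ independently, and leaves the $\omega_a$ unchanged.

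Thus (d) can be achieved on each edge by an arbitrarily small perturbation. The set where it fails is semialgebraic and has empty interior. It is therefore contained in a proper real algebraic subset of $\mathcal V$.
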